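\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcounter{num}[section]
\renewcommand{\thenum}{\thesection.\arabic{num}}
\newcommand{\num}[1]{\par\bigskip\noindent\refstepcounter{num}{\bf(\thenum)}\ {\it #1}\ }
\newenvironment{stat}[1]{\par\bigskip\noindent\refstepcounter{num}{\bf(\thenum)}\ {\sc #1.}--- \it}{\par\medskip}
\newenvironment{thm}{\par\medskip\noindent{\sc Theorem.}--- \it}{\par\medskip}
\newenvironment{pf}{\par\noindent{\it Proof.}\ }{\hfill$\square$\par\medskip}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\g}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\hv}{h^{\vee}}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Pic}{Pic}
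\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gr}{Gr}

\begin{document}

\title{The Atiyah--Jones conjecture for simple groups\\
and the moduli of $G$-bundles over ruled surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a simple, simply connected complex algebraic group with compact form $K$. We prove the Atiyah--Jones conjecture for $K$-instantons on $S^4$, the exceptional groups included. We then prove its homological form for semistable $G$-bundles on every rational or birationally ruled surface, with any polarization: as $c_2$ grows, the integral homology of the moduli stack converges to that of the space of maps to $BG$. For rational surfaces and $G$ not of type $A$ or $C$, we deduce the Picard group of the stack.
\end{abstract}

\section{Introduction.}

\num{}\label{thA}
Let $G$ be a simple, simply connected algebraic group over $\C$. Let $S$ be a smooth projective surface and $H$ an ample divisor on $S$. Topological $G$-bundles on $S$ are classified by an integer $c_2$. It is normalized by $c_2(\ad E)=2\hv c_2(E)$, where $\hv$ is the dual Coxeter number. Denote by $\cB^{ss}_k$ (resp. $\cB^s_k$) the stack of slope semistable (resp. stable) $G$-bundles with $c_2=k$. The universal bundle maps its homotopy type to the corresponding component $\Map_k(S,BG)$ of the space of continuous maps.

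\begin{thm}
Suppose that $S$ has Kodaira dimension $-\infty$, and fix $i$. For all large $k$, the maps
$$H_i(\cB^s_k,\Z)\longrightarrow H_i(\cB^{ss}_k,\Z)\longrightarrow H_i(\Map_k(S,BG),\Z)$$
are isomorphisms.
\end{thm}

Let $d$ run over the degrees of the basic invariants of $G$, and let $b_j$ be the Betti numbers of $S$. By Thom's description of the cohomology of mapping spaces, the Poincar\'e series of the coarse moduli space of stable $G$-bundles tends to
$$\prod_d\frac{(1+t^{2d-1})^{b_1}(1+t^{2d-3})^{b_3}}{(1-t^{2d})(1-t^{2d-2})^{b_2}(1-t^{2d-4})},$$
where the factor $1-t^0$ is omitted.

For $G=SL_2$, theorems of this kind are due to Hurtubise and Milgram \cite{HM} on ruled surfaces and to Gasparim \cite{Ga} on rational surfaces. Coskun and Woolf \cite{CW} proved that the Betti numbers of moduli of torsion-free sheaves stabilize on rational surfaces, under a condition on $H$. Taubes \cite{Ta} determined the limit of the instanton moduli spaces of a four-manifold; this does not say that the limit is reached at a finite stage. We know of no earlier stabilization theorem for an exceptional group.

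\num{}\label{thB}
Let $K\subset G$ be a maximal compact subgroup and $I_k$ the moduli space of based $K$-instantons of charge $k$ on $S^4$. The space of all based connections has the homotopy type of $\Omega^3_kK$. Atiyah and Jones \cite{AJ} conjectured that $I_k\to\Omega^3_kK$ is an equivalence in a range of degrees growing with $k$.

\begin{thm}
The map $H_i(I_k,\Z)\to H_i(\Omega^3_kK,\Z)$ is bijective for $i<\lfloor k/2\rfloor$ and surjective for $i=\lfloor k/2\rfloor$. If $K$ is not isomorphic to a group $Sp(n)$, the same holds for homotopy groups.
\end{thm}

The conjecture was proved by Boyer, Hurtubise, Mann and Milgram \cite{BHMM} for $SU(2)$, and by Tian \cite{Ti} for the classical groups (see also Kirwan \cite{Ki}). Together with their results, the theorem settles it for every $K$.

\num{}\label{thC}
For a smooth projective curve $C$, the Picard group of $\Bun_G(C)$ is infinite cyclic \cite{LS,Te}. On rational surfaces we obtain the following counterpart. For $SL_2$, compare J.~Li \cite{Li}.

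\begin{thm}
Suppose that $S$ is rational and that $G$ is exceptional or $\mathrm{Spin}_n$ with $n\geq7$. For large $k$ there is an isomorphism $\Pic(S)\to\Pic(\cB^{ss}_k)$. It sends the class of a smooth rational curve $C$ to the pullback of the positive generator of $\Pic(\Bun_G(C))$.
\end{thm}

\num{}
The proofs use a fibration $S\to B$ in rational curves. The theta divisor of $\Bun_G(\PP^1)$ attaches to a bundle a divisor of jumping fibres on $B$, and so describes the bundle as a labelled configuration of points. This point of view comes from Segal \cite{Se}, Gravesen \cite{Gr} and \cite{BHMM,HM}. For arbitrary $G$ and $S=\PP^1\times\PP^1$ it is the factorization of Braverman, Finkelberg and Gaitsgory \cite{BFG}.

The main step is (\ref{fib}): restriction to any fibre, even a singular one, is a homology fibration in a growing range. We use it to identify the limit, which Gravesen had done for products, and to fill in the singular fibres. Two dimension estimates then lead to an arbitrary polarization.

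Our method does not treat surfaces of non-negative Kodaira dimension, and we give no explicit range in (\ref{thA}).

\section{Some topology.}

\num{Conventions.}\label{conv}
Homology has integer coefficients, and a stack also stands for its homotopy type. A map is {\it $n$-acyclic} if it is bijective on $H_i$ for $i<n$ and surjective on $H_n$. A sequence of maps indexed by $k$ is a {\it stable equivalence} if it is $n(k)$-acyclic with $n(k)\to\infty$.

In a local complete intersection, the inclusion of the complement of a closed subset of codimension $c$ is $(c-1)$-connected \cite{HaL}. This passes to stacks by means of an atlas. For a smooth projective curve $C$, the map $\Bun_G(C)\to\Map(C,BG)$ is a weak equivalence \cite{AB,Te}.

\begin{stat}{Lemma}\label{sub}
Let $f:X\to W$ be a submersion of manifolds.

(a) Let $X'\to W$ be a submersion or a product. A map $X\to X'$ over $W$ which is $n$-acyclic on every fibre is $n$-acyclic.

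(b) Suppose that $W$ is covered by open sets $W'$ admitting a map $W'\times T\to f^{-1}(W')$ over $W'$, with $T$ a manifold, which is $n$-acyclic on every fibre. Then the map from a fibre of $f$ to the homotopy fibre is $(n-1)$-acyclic.
\end{stat}

\begin{pf}
The complex $Rf_!f^!\Z$ is functorial in $X$. Its stalks compute the homology of the fibres. Tensoring it with the dualizing complex of $W$ and applying $R\Gamma_c$ computes the homology of $X$. For a product, use the constant complex of chains on the fibre. This gives (a).

In (b), it follows that the inclusion of a fibre in the inverse image of a small ball is bijective on $H_i$ for $i<n$. We conclude by the argument of \cite[Proposition 5]{MS}, applied in these degrees.
\end{pf}

We will apply the lemma to smooth morphisms of quotient stacks of finite type, replacing these by finite dimensional Borel constructions.

\num{Configurations.}\label{conf}
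Let $U$ be the interior of a compact connected parallelized surface with non-empty boundary. We need two known results about the operation of adding a point near an end of $U$.

$(a)$ Let $C_l(U;Z)$ be the space of $l$ unordered distinct points of $U$ with labels in a connected space $Z$. Then $C_l(U;Z)\to C_{l+1}(U;Z)$ is bijective on $H_i$ for $i\leq l/2$ \cite{RW}.

$(b)$ Let $A$ be an $E_2$-algebra in spaces with $\pi_0(A)=\mathbb N$, and let $\int_UA$ be its topological chiral homology. The scanning map $\int_UA\to\Map_c(U,B^2A)$ is natural in $U$ and $A$. It induces an isomorphism in homology in the limit over the addition of points \cite{Mi}.

\section{The jumping divisor.}

In this section and the next two, $\pi:S\to B$ is a morphism onto a smooth projective curve, with general fibre $\PP^1$. We fix a section $D$ and a $G$-bundle $P$ on $D\simeq B$. A {\it framing} of a bundle on a subscheme of $S$ is an isomorphism with $P$ along $D$. We write $V=\ad E$. This bundle is self-dual.

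\num{Bundles on a fibre.}\label{Y}
Let $F$ be the fibre over $b\in B$. Denote by $Y_b^m$ the smooth stack of framed $G$-bundles on the divisor $mF$, and put $Y_b=Y^1_b$. The maps
$$Y_b^m\longrightarrow Y_b\longrightarrow\Map_*(F,BG)$$
are weak equivalences of simply connected spaces.

Indeed, the extensions of a bundle to a square-zero thickening of a curve form the quotient of an affine space by a vector group. So we may replace $mF$ by $F_{\rm red}$, which is a tree of projective lines. Attaching these one at a time reduces us to (\ref{conv}) for $\PP^1$. In that case the space is $\Omega K$.

\num{The theta divisor.}\label{theta}
The $Y_b$ are the fibres of a stack $\mathcal Y$ smooth over $B$. Since $R\pi_*\cO(-D)=0$, the trivial bundle satisfies $H^*(F,V(-D))=0$. Conversely, a bundle with this property is an open point of the irreducible stack $Y_b$, so it is trivial.

The non-trivial bundles therefore form the zero set of the canonical section of the determinant of cohomology of $V(-D)$. Let $\Theta\subset\mathcal Y$ be this divisor, with its reduced structure. It contains no $Y_b$.

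For $F=\PP^1$, the stack $Y_b$ is the quotient of the affine Grassmannian $\Gr$ by the kernel of $G(\C[z^{-1}])\to G$. There $\Theta$ is the complement of the big cell; it is irreducible and generates $\Pic(\Gr)$. The adjoint representation has Dynkin index $2\hv$, so the canonical section has divisor $2\hv\Theta$ \cite{KNR,LS}.

A point $y\in Y_b^m$ is a jet of a section of $\mathcal Y$. Its {\it order} is its order of contact with $\Theta$, an element of $\{0,\dots,m\}$.

\begin{stat}{Lemma}\label{contact}
Let $c_b(a)$ be the codimension of the locus of order $\geq a$ in $Y_b^m$, for $m\geq a$. Then $c_b(a)\to\infty$ as $a\to\infty$. If $F$ is smooth, then $c_b(a)=a$.
\end{stat}

\begin{pf}
The stack $Y_b$ has open substacks of finite type whose complement has arbitrarily large codimension: bound the splitting types on the components of $F$. So it suffices to work in a chart of $\mathcal Y$ of finite type.

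Let $t$ be a coordinate at $b$. Choose local coordinates $(t,x',x)$ on the chart in which $\Theta$ is defined by a Weierstrass polynomial in $x$. Its degree can be bounded by a constant $d$. Suppose that a section $(x'(t),x(t))$ has order $\geq a$. Then $x(t)$ agrees to order $a/d$ with one of the Puiseux roots determined by $x'(t)$. This imposes at least $\lfloor a/d\rfloor$ conditions.

If $F$ is smooth, then $Y_b^m$ is the stack of $(m-1)$-jets in $Y_b$. The $G(\C[[z]])$-orbits in $\Gr$ form a smooth atlas of $Y_b$, because $\g[[z]]$ and $z^{-1}\g[z^{-1}]$ are complementary. The trace of $\Theta$ on an orbit pulls back to an open subset of a Richardson variety in the affine flag variety. So it has rational singularities \cite{KS}. The jet schemes of a hypersurface with rational singularities have the expected dimension \cite{Mu}.
\end{pf}

\num{}\label{M}
Let $M_k$ be the stack of framed bundles on $S$ with $c_2=k$ which are trivial on the general fibre. Such a bundle $E$ defines a section of $\mathcal Y$. Its {\it jumping divisor} $\Delta(E)$ is the pullback of $\Theta$ by this section. Away from $\Delta(E)$, the framing extends uniquely to an isomorphism $E\simeq\pi^*P$.

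We have $\pi_*V(-D)=0$. By (\ref{theta}), the sheaf $R^1\pi_*V(-D)$ is torsion, of length $c=2\hv\,{\rm mult}_b\Delta(E)$ at $b$. Riemann--Roch then gives $\deg\Delta(E)=k$. The cokernel of $\pi_*V\to\ad P$ embeds in this torsion sheaf. With $V_0=\pi^*\ad P$, this and self-duality give
\begin{equation}\label{poles}
t^cV_0\subset V\subset t^{-c}V_0\qquad\text{near }F.
\end{equation}
The subsheaf $V$ determines $E$, because $G\to GL(\g)$ is finite and $S$ is normal.

\begin{stat}{Proposition}\label{smooth}
The stack $M_k$ is a smooth separated algebraic space of finite type, of dimension $2\hv k$. The restriction maps $\rho_m:M_k\to Y_b^m$ are smooth.
\end{stat}

\begin{pf}
Framed bundles in $M_k$ have no automorphisms. By (\ref{poles}) they form a bounded family, which maps injectively to a relative Quot scheme over the symmetric product $B^{(k)}$. For all $m\geq0$, the sheaf $R^1\pi_*V(-D-mF)$ is torsion, so $H^2(S,V(-D-mF))=0$. This gives both smoothness statements and the dimension.
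\end{pf}

\num{Factorization.}\label{fact}
For an analytic open set $U\subset B$, let $M_k(U)\subset M_k$ be the open set where $\Delta(E)\subset U$, and put $M(U)=\coprod_kM_k(U)$. By gluing with $\pi^*P$ and GAGA, this manifold depends only on the restriction of $(S,D,P)$ to $U$. For disjoint $U$ and $U'$, gluing gives an isomorphism
$$M(U)\times M(U')\simeq M(U\sqcup U'),\qquad (E,E')\mapsto E+E'.$$

\begin{stat}{Lemma}\label{det}
Let $y\in Y_b^m$ have order $a$, with $m>12\hv a$. There is a unique $E_y\in M_a$ which restricts to $y$. If $b\in U$, the fibre of $\rho_m:M_k(U)\to Y_b^m$ over $y$ is $\Aut(y)\times M_{k-a}(U\smallsetminus b)$, and $\Aut(y)$ is contractible.
\end{stat}

\begin{pf}
There is no obstruction to extending $y$ to the formal neighbourhood of $F$. The extension is algebraic over the completed local ring at $b$. It is trivial on the generic fibre, since $a<m$. Gluing it with $\pi^*P$ gives $E_y$.

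Let $E,E'\in M_a$ both restrict to $y$, with adjoint bundles $V,V'$. Put $c=2\hv a$. By (\ref{poles}), multiplication by $t^{4c}$ on $\mathcal Hom(V,V')$ factors through a trivial bundle near $F$. So it kills $R^1\pi_*\mathcal Hom(V,V')$. The isomorphism $V|_{mF}\simeq V'|_{mF}$, reduced modulo $t^{m-4c}$, therefore lifts to a homomorphism $u:V\to V'$ near $F$.

On the generic fibre, $u$ is a matrix constant along the fibre. Restriction to $D$ shows that this matrix is congruent to $1$ modulo $t^{m-4c}$. Then (\ref{poles}) gives $(u-1)V\subset t^{m-6c}V\subset tV$. Hence $V=uV\subset V'$. By symmetry $V=V'$, so $E=E'$.

The description of the fibre now follows from (\ref{fact}). An automorphism of $y$ has constant characteristic polynomial on $F_{\rm red}$ and is trivial at $F\cap D$. So $\Aut(y)$ is unipotent.
\end{pf}

\num{}\label{Za}
For a smooth fibre, let $Z_a\subset M_a$ be the locus where $\Delta(E)=ab$. By (\ref{contact}) and (\ref{smooth}) we have, as in \cite{BFG},
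$$\dim Z_a=(2\hv-1)a.$$
The jets of order one form a smooth irreducible stack, so $Z_1$ is smooth and connected by (\ref{det}).

It follows that $M_k(U)$ is connected if $U$ is connected and carries no singular fibre. Indeed, the bundles with reduced $\Delta(E)$ form a dense connected subset.

\section{Adding jumping fibres.}

\num{}\label{std}
Call an open set $U\subset B$ {\it standard} if it is homeomorphic to the interior of a compact connected surface with non-empty boundary, it admits a holomorphic immersion into $\C$, and $(S,D,P)$ is trivial over it. We fix such an immersion and trivialization. Translations then identify a point of $M(U)$ with a finite subset of $U$ labelled by $\coprod_{a>0}Z_a$.

Let $U'\subset U$ be the complement of a closed collar of one end. Let $e\in M_1$ have its jumping point in the interior of this collar.

\begin{stat}{Proposition}\label{stab}
The inclusion $M_k(U')\subset M_k(U)$ is bijective on homology. The map $M_k(U')\to M_{k+1}(U)$, $E\mapsto E+e$, is $\lfloor k/2\rfloor$-acyclic.
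\end{stat}

\begin{pf}
Thicken the second map to an open embedding $M_k(U')\times\beta\subset M_{k+1}(U)$, where $\beta$ is a ball around $e$. Let $R$ be the complement, and put $d=2\hv(k+1)$. By Poincar\'e duality, we must show that $H_c^j(R)=0$ for $j\geq2d-k/2$.

Stratify $M_{k+1}(U)$ by the multiplicities of $\Delta$. Consider a stratum $\Sigma$ with $s$ multiple points, of total multiplicity $a\geq2s$, and with $l=k+1-a$ simple points. Forgetting the labels of the multiple points gives a fibre bundle $\Sigma\to\Sigma'$. Its fibre has dimension $(2\hv-1)a$, and $\Sigma'$ is a complex manifold of dimension $s+2\hv l$. The set $\Sigma\smallsetminus R$ is the inverse image of an open set $\Sigma''\subset\Sigma'$.

The spaces $\Sigma'$ and $\Sigma''$ are fibred over the configuration spaces of the multiple points in $U$ and in $U'$. These two bases are homotopy equivalent. Over a configuration $Q\subset U'$, the inclusion of the fibres is
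$$C_{l-1}(U'\smallsetminus Q;Z_1)\times\beta\subset C_l(U\smallsetminus Q;Z_1).$$
By (\ref{conf}\,$a$), we get $H_i(\Sigma',\Sigma'';\mathcal L)=0$ for $i\leq(l-1)/2$ and every local system $\mathcal L$ coming from the base. For $l=0$ this assertion is empty.

The compactly supported cohomology groups of the fibres of $\Sigma\to\Sigma'$ form such local systems. By duality on $\Sigma'$ and the Leray spectral sequence, $H^j_c(\Sigma\cap R)\neq0$ implies
$$j<2(s+2\hv l)-\frac{l-1}2+2(2\hv-1)a=2d-2(a-s)-\frac{k-a}2\leq2d-\frac k2 .$$
This proves the second assertion. The same argument proves the first, where all the relative homology groups vanish.
\end{pf}

\begin{stat}{Proposition}\label{fib}
Let $U\subset B$ be open and $b\in U$. Let $\DD$ be a disc around $b$ with closure in $U$, such that $\pi$ is smooth over $\DD\smallsetminus b$. Suppose that, for all $j\geq0$ and $e\in M_j(\DD\smallsetminus b)$, the maps
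\begin{equation}\label{hyp}
M_k(U\smallsetminus\overline\DD)\longrightarrow M_{k+j}(U\smallsetminus b),\qquad E\mapsto E+e,
\end{equation}
form a stable equivalence. Then so do the maps from $M_k(U\smallsetminus b)$ to the homotopy fibre of $M_k(U)\to Y_b$.
\end{stat}

\begin{pf}
Fix $n$. By (\ref{contact}), choose $a_0$ with $c_b(a_0+1)\geq n+3$, and then $m>12\hv a_0$. Let $W\subset Y_b^m$ be the open substack of jets of order $\leq a_0$. It is of finite type by (\ref{det}). As $\rho_m$ is smooth, the inclusions $W\subset Y^m_b$ and $\rho_m^{-1}(W)\subset M_k(U)$ are $(n+2)$-connected. The fibre of $\rho_m$ over the trivial jet is $M_k(U\smallsetminus b)$. By (\ref{Y}), it is thus enough to verify the hypothesis of (\ref{sub}\,b) for $\rho_m^{-1}(W)\to W$ when $k$ is large.

Take a point of a chart of $W$, lying over a jet $y$ of order $a$. The map $M_a(\DD)\to Y_b^m$ is smooth and its image contains $y$. So it has a section $\sigma$ over a neighbourhood $W'$ of our point. Consider the map over $W'$ given by
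$$(w,E)\mapsto\sigma(w)+E,\qquad (w,E)\in W'\times M_{k-a}(U\smallsetminus\overline\DD).$$

Let $w\in W'$ lie over a jet $y'$, of order $a'\leq a$. Then $\sigma(w)=E_{y'}+e$ with $e\in M_{a-a'}(\DD\smallsetminus b)$. By (\ref{det}), up to the contractible factor $\Aut(y')$, our map on the fibres over $w$ is
$$M_{k-a}(U\smallsetminus\overline\DD)\longrightarrow M_{k-a'}(U\smallsetminus b),\qquad E\mapsto E+e.$$
Its homotopy class does not depend on $e$, by (\ref{Za}). There are finitely many pairs $a'\leq a\leq a_0$. So all these maps are $n$-acyclic for large $k$.
\end{pf}

\section{The limit.}

\num{}
Let $\Gamma(U)$ be the classifying space of topological $G$-bundles on $S$ identified with $\pi^*P$ over $D\cup\pi^{-1}(B\smallsetminus U)$. As $P$ is topologically trivial, this is the space of maps $S\to BG$ sending that subset to the base point. Let $\Gamma_k(U)$ be the part where $c_2=k$. Forgetting the holomorphic structure gives maps $M_k(U)\to\Gamma_k(U)$, compatible with inclusions and disjoint unions.

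For standard $U$ we have $\Gamma(U)\simeq\Map_c(U,X)$, where $X=\Map_*(\PP^1,BG)\simeq\Omega K$.

\begin{stat}{Proposition}\label{open}
If $U$ is standard, then $M_k(U)\to\Gamma_k(U)$ is $\lfloor k/2\rfloor$-acyclic.
\end{stat}

\begin{pf}
Take first $S=\PP^1\times\PP^1$, with $D$ a constant section and $P$ trivial. On round discs in $\C$, the functor $M$ sends inclusions to homotopy equivalences, as one sees by rescaling. By (\ref{fact}) it defines an $E_2$-algebra $A$, and $\pi_0(A)=\mathbb N$. Put $X'=B^2A$, a simply connected space. The $E_2$-map $A\to\Omega^2X$ corresponds to a map $\gamma:X'\to X$.

Now let $U$ be any standard open set. Let $\Omega$ run over the finite disjoint unions of small discs in $U$. For $E\in M(U)$, those $\Omega$ which contain $\Delta(E)$ form a cofiltered set. Hence $M(U)$ is the homotopy colimit of its open subsets $M(\Omega)$ \cite[A.3.1]{Lu}. This colimit is $\int_UA$ \cite[5.5.2]{Lu}. So our map factors, naturally in $U$, as
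$$M_k(U)\longrightarrow\Map_c(U,X')_k\stackrel{\gamma}{\longrightarrow}\Map_c(U,X)_k .$$
The first arrow is $\lfloor k/2\rfloor$-acyclic by (\ref{stab}) and (\ref{conf}\,$b$). It remains to prove that $\gamma$ is a weak equivalence.

Take $U=\C$ and $b=0$. The hypothesis of (\ref{fib}) holds, by (\ref{stab}) applied repeatedly. The restriction map $M_k(\C)\to Y_0\simeq X$ is the composite
$$M_k(\C)\longrightarrow\Omega^2_kX'\stackrel{{\rm ev}_0}{\longrightarrow}X'\stackrel{\gamma}{\longrightarrow}X .$$
The map ${\rm ev}_0$ is null-homotopic: move $0$ to infinity. So the homotopy fibres of $M_k(\C)$ and of $\Omega^2_kX'$ over $X$ are the products of these spaces with $\Omega X$. The maps between these fibres form a stable equivalence.

By (\ref{fib}), the composite
$$M_k(\C^*)\longrightarrow\Map_c(\C^*,X')_k\simeq{\rm hofib}({\rm ev}_0)\longrightarrow{\rm hofib}(\gamma\circ{\rm ev}_0)$$
is then a stable equivalence. So is its first arrow, hence so is its last. But the last arrow is
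$${\rm id}\times\Omega\gamma:\ \Omega^2_kX'\times\Omega X'\longrightarrow\Omega^2_kX'\times\Omega X .$$
Thus $\Omega\gamma$ is bijective on all homology groups. Being a map of connected loop spaces, it is a weak equivalence, and so is $\gamma$.
\end{pf}

\num{Proof of Theorem \ref{thB}.}
For $S=\PP^1\times\PP^1$, the space $M_k(\C)$ classifies bundles framed on the two lines at infinity. Equivalently, it classifies bundles on $\PP^2$ framed on a line. It is identified with $I_k$ by Donaldson's theorem \cite{Do}.

That theorem is stated for classical groups; we recall how it extends. Apply it to $V=\ad E$. The Lie bracket spans a trivial summand of the framed bundle $V^*\otimes V^*\otimes V$, with a complement orthogonal to it at infinity. By the uniqueness part of the theorem, the induced connection splits in the same way. So the bracket is parallel, and the instanton on $V$ comes from a unique based $K$-instanton.

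Since $\Gamma_k(\C)\simeq\Omega^3_kK$, the statement on homology is (\ref{open}). If $K$ is not symplectic, then $\pi_4(K)=0$. By Whitehead's theorem, it then suffices to show that $I_k$ is simply connected.

The group $\pi_1(I_k)$ is a quotient of the fundamental group of the dense Zariski open subset $C_k(\C;Z_1)$. Instantons of charge one come from the $SU(2)$ of a long root \cite[\S8]{AHS}. So $Z_1$ has the homotopy type of the minimal nilpotent orbit, which is simply connected outside the symplectic case. Therefore $\pi_1(I_k)$ is generated by braids with one fixed label.

Choose this label to be induced from a subgroup $SL_3\subset G$ generated by long root subgroups. The braids then lie in the image of the space $I_k$ for $SL_3$. That space is simply connected: its complement has codimension two in the manifold of framed torsion-free sheaves, which has the homotopy type of a complex with only even cells \cite{NY}. \hfill$\square$

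\begin{stat}{Proposition}\label{closed}
The maps $M_k\to\Gamma_k(B)$ form a stable equivalence, in a range independent of $P$.
\end{stat}

\begin{pf}
A $G$-bundle is trivial on every affine curve. So we can choose points $b_1,\dots,b_s$, independently of $P$, whose complement is standard. Choose discs $\DD_i$ around them with disjoint closures. Consider the open sets $U$ obtained from $B$ by removing, for each $i$, either $\overline\DD_i$, or $b_i$, or nothing. We show that $M_k(U)\to\Gamma_k(U)$ is a stable equivalence, by induction on the number of $b_i$ in $U$. If there is none, apply (\ref{open}).

Let $b=b_i\in U$ and $\DD=\DD_i$. The analogues of the maps (\ref{hyp}) for $\Gamma$ are homotopy equivalences. By induction, the hypothesis of (\ref{fib}) is therefore satisfied. Compare its conclusion with the fibration
$$\Gamma_k(U\smallsetminus b)\longrightarrow\Gamma_k(U)\longrightarrow\Map_*(F,BG).$$
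The bases agree by (\ref{Y}), and the maps on fibres form a stable equivalence by induction. The Serre spectral sequence completes the step. All the bounds depend only on data over the standard sets and the $\DD_i$, where $P$ is trivial.
\end{pf}

Let $\cN_k$ be the stack of unframed bundles on $S$ with $c_2=k$ which are trivial on the general fibre. On $\PP^2$, define $\cN_k$ in the same way, using the lines through a fixed point.

\begin{stat}{Corollary}\label{N}
The stack $\cN_k$ is smooth, and the maps $\cN_k\to\Map_k(S,BG)$ form a stable equivalence. This holds also for $S=\PP^2$.
\end{stat}

\begin{pf}
Since $H^2(V(-D))=0$, the restriction $\cN_k\to\Bun_G(D)$ is smooth. Its fibres are the spaces $M_k$. By (\ref{closed}) and (\ref{sub}\,a), the map from $\cN_k$ to the pullback of the fibration $\Map_k(S,BG)\to\Map(D,BG)$ is a stable equivalence over every open substack of $\Bun_G(D)$. Taking all of $\Bun_G(D)$ proves the first case.

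For $\PP^2$, blow up the point and let $D$ be the exceptional curve. Then take the open substack $BG\subset\Bun_G(D)$.
\end{pf}

\section{Two dimension estimates.}

From now on $H$ is very ample, which does not affect stability. We put $r=\dim G$ and $V(j)=V(jH)$. The word {\it bounded} means bounded independently of $E$ and $k$.

\num{}
For $A\geq0$, let $\cB^A_k$ be the stack of $G$-bundles with $c_2=k$ and $\mu_{\max}(V)\leq A$. We have $\cB_k^0=\cB_k^{ss}$ \cite{AAB}. The number of sections of a torsion-free sheaf is bounded in terms of its rank and $\mu_{\max}$ \cite[3.3]{HL}. So $h^0(V)$ and $h^2(V)$ are bounded on $\cB_k^A$. The expected dimension is
$$d_k=-\chi(V)=2\hv k-r\chi(\cO_S).$$

The first estimate holds on every surface. For vector bundles it is the basis of the generic smoothness theorems of Donaldson, Zuo, Gieseker--Li and O'Grady (see \cite[Chapter 9]{HL}). The first step of the proof is Donaldson's.

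\begin{stat}{Proposition}\label{gs}
Fix $A$, $n\geq0$ and $c_0$. For large $k$, the locus in $\cB_k^A$ where $H^0(V(n))\neq0$ has dimension $<d_k-c_0$.
\end{stat}

\begin{pf}
Let $\mathcal Z$ be a reduced component of this locus, of dimension $\geq d_k-c_0$. Let $E$ be a very general point of $\mathcal Z$. We show that $k$ is bounded.

\medskip\noindent{\it Step 1:} The tangent space of $\mathcal Z$ has bounded codimension in $H^1(V)$. Every $s\in H^0(V(j))$ extends to first order along $\mathcal Z$. So $\ad s:H^1(V)\to H^1(V(j))$ kills this tangent space, and its rank is bounded independently of $j$ and $s$.

By Flenner's theorem \cite[7.1]{HL}, there is $m_0$ such that $\mu_{\max}(V|_C)\leq mA$ for general $C\in|mH|$ whenever $m\geq m_0$. Fix $l\geq m_0$ with $(lH-K_S)\cdot H>A+1$. Restriction to a general curve in $|lH|$ shows that $H^1(V)\to H^1(V(l))$ has bounded cokernel. Hence the rank of $\ad s$ on $H^1(V(l))$ is at most a constant $c_1$. Fix $m>\max(m_0,c_1)$ and put $e=l+m$.

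\medskip\noindent{\it Step 2:} Let $\fa_j\subset V$ be the image of $H^0(V(j))\otimes\cO(-j)$. These subsheaves increase with $j$. We claim that
\begin{equation}\label{br}
[\fa_j,V]\subset\fa_{j+e}\qquad\text{outside a finite set.}
\end{equation}
Let $s\in H^0(V(j))$, and let $J$ be the image of $\ad s$ in $Q=(V/\fa_{j+e})(j)$. Suppose that the support of $J$ contains a curve. A general $C\in|mH|$ meets that curve in at least $m$ points; let $\Sigma$ consist of $m$ of them. The local equation $\varphi$ of $C$ is not a zero divisor on $Q/J$.

The group $H^1(C,V(e)(-\Sigma))$ is dual to $H^0(C,V(K_S-lH)(\Sigma))$. This vanishes, because the maximal slope is negative. So $H^0(C,V(e))$ maps onto the sum of the fibres at the points of $\Sigma$.

Let $\delta:H^0(C,V(e))\to H^1(V(l))$ be the boundary map, and let $T$ be the kernel of $\ad s\circ\delta$. For $\tau\in T$, the section $[s,\tau]$ lifts to $H^0(S,V(j+e))$. The codimension of $T$ is at most $c_1<m$, so $T$ spans the fibre at some $p\in\Sigma$. It follows that $J_p\subset\varphi Q_p$, hence $J_p=\varphi J_p$. By Nakayama's lemma $J_p=0$, a contradiction.

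\medskip\noindent{\it Step 3:} Consider the non-zero sheaves $\fa_n\subset\fa_{n+e}\subset\fa_{n+2e}\subset\cdots$. If two consecutive ones have the same rank, then by (\ref{br}) their generic fibre is an ideal in a simple Lie algebra. So $\fa_{j_0}$ has rank $r$, where $j_0=n+re$. It contains $\cO(-j_0)^r$, so the divisor of $V/\fa_{j_0}$ has degree at most $rj_0H^2$.

Hence $\fa_j=\fa_{j+e}$ outside a finite set, for some bounded $j$. At the generic point of each curve, $\fa_j$ is then an ideal of $V$. The operators $\ad v$ generate ${\rm End}(V)$, by Burnside's theorem and Nakayama's lemma. So $\fa_j=V(-N)$ outside a finite set, for an effective divisor $N$.

Put $L=jH-N$. The bundle $V(L)$ is generated by its sections outside a finite set, so it is nef and satisfies $c_2\leq c_1^2$. Also $0\leq L\cdot H\leq jH^2$. With the Hodge index theorem we obtain
$$2\hv k\leq\binom{r+1}2L^2\leq\binom{r+1}2j^2H^2 .$$
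Thus $k$ is bounded.
\end{pf}

\begin{stat}{Proposition}\label{uns}
Suppose $S$ has Kodaira dimension $-\infty$. The codimension of $\cN_k\smallsetminus\cB^A_k$ in $\cN_k$ tends to infinity with $A$, uniformly in $k$.
\end{stat}

\begin{pf}
On $\PP^2$, a bundle trivial on the general line through a point is semistable. Otherwise let $f$ be the class of a fibre of $\pi$.

Let $E$ be a general point of a component of $\cN_k\smallsetminus\cB_k^A$. Let $\fp\subset V$ be the part of slopes $\geq0$ in the Harder--Narasimhan filtration, and put $Q=V/\fp$. Outside a finite set, $\fp$ comes from a parabolic reduction of $E$ \cite{AAB}, which deforms along the component. Removing a finite set is injective on $H^1(Q^{**})$. So the tangent space of the component lies in the kernel of $H^1(V)\to H^1(Q^{**})$.

The cokernel of this map has dimension at most $h^2(\fp)=h^0(\fp^*(K_S))$. This is bounded independently of $A$, because $\mu_{\max}(\fp^*)\leq0$. It therefore suffices to prove that
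\begin{equation}\label{chi}
\chi(Q^{**})\leq-\frac{\mu_{\max}(V)}{H\cdot f}+{\rm const}.
\end{equation}

Let $Q_1,\dots,Q_s$ be the Harder--Narasimhan factors of $Q$, of ranks $r_j$ and slopes $0>\mu_1>\dots>\mu_s=-\mu_{\max}(V)$. Put $\xi_j=c_1(Q_j)/r_j$. Bogomolov's inequality gives
$$\chi(Q^{**})\leq\sum_j\chi(Q_j^{**})\leq\sum_jr_j\Bigl(\tfrac12\,\xi_j(\xi_j-K_S)+\chi(\cO_S)\Bigr).$$
Write $\xi_j=x_jf+y_jH+\nu_j$, with $\nu_j$ orthogonal to $f$ and $H$. Using $f^2=0$ and $K_S\cdot f=-2$, we find
$$\xi_j(\xi_j-K_S)=2y_j\mu_j+\frac{2\mu_j}{H\cdot f}-y_j^2H^2+\nu_j^2+\ell(y_j,\nu_j),$$
where $\ell$ is a fixed linear form. The sum of the last three terms is bounded above, by the Hodge index theorem.

Since $V$ is trivial on the general fibre, its quotients have non-negative degree there. Thus $\sum_{j\geq i}r_jy_j\geq0$ for every $i$. With $\mu_0=0$, we get
$$\sum_jr_jy_j\mu_j=\sum_i(\mu_i-\mu_{i-1})\sum_{j\geq i}r_jy_j\leq0 .$$
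Finally $\sum_j r_j\mu_j\leq-\mu_{\max}(V)$, and (\ref{chi}) follows.
\end{pf}

\section{The stack of semistable bundles.}

\num{Proof of Theorem \ref{thA}.}\label{pfA}
The surface $S$ is either $\PP^2$ or fibred in rational curves, so $\cN_k$ is defined. Put $c=i+4$. By (\ref{uns}), fix $A$ such that $\cN_k\smallsetminus\cB_k^A$ has codimension $\geq c$ in $\cN_k$.

Let $C$ be a fixed effective divisor, possibly zero. The dual of $H^2(V(-C))$ embeds in $H^0(V(n))$ for a fixed $n$. By (\ref{gs}), for large $k$ we have $H^2(V(-C))=0$ outside a closed substack of $\cB^A_k$ of dimension $\leq d_k-c$. Where this vanishing holds, restriction to any smooth curve contained in $C$ is a smooth morphism. We use this for three choices of $C$.

First take $C=0$. It follows that $\cB_k^A$ has pure dimension $d_k$. It is therefore a local complete intersection, and it is smooth outside codimension $c$.

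Next take a smooth curve $C\in|mH|$ of genus $g>c$. If $E$ is not stable, neither is $E|_C$. Indeed, a destabilizing reduction is defined outside a finite set; restrict its Pl\"ucker line to $C$ and saturate. By Riemann--Roch, the bundles on $C$ with such a reduction to a proper parabolic subgroup $P'$ form a family of dimension $\leq(g-1)\dim P'$. So they have codimension $\geq g-1$ in $\Bun_G(C)$. Hence $\cB_k^A\smallsetminus\cB_k^s$ has codimension $\geq c$.

Finally take for $C$ the union of $c$ smooth fibres, or of $c$ lines of the pencil on $\PP^2$. Where $H^2(V(-C))=0$, restriction to the components is a smooth map to $\Bun_G(\PP^1)^c$. A bundle outside $\cN_k$ is non-trivial on each component. Hence $\cB_k^A\smallsetminus\cN_k$ has codimension $\geq c$.

By (\ref{conv}), all the inclusions
$$\cB_k^s\subset\cB_k^{ss}\subset\cB_k^A\supset\cB_k^A\cap\cN_k\subset\cN_k$$
are bijective on $H_i$. They commute with the maps to $\Map_k(S,BG)$, so the theorem follows from (\ref{N}). \hfill$\square$

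\num{Proof of Theorem \ref{thC}.}
Up to homotopy, $S$ is a wedge of $2$-spheres with one $4$-cell attached. For the groups considered, $\pi_4(K)=\pi_5(K)=0$. Restriction to the wedge then shows that $\Map_k(S,BG)$ is simply connected, with $\pi_2=H^2(S,\Z)$. By Theorem \ref{thA}, for large $k$ we have $H^1(\cB_k^{ss},\Z)=0$, and the slant product with the universal class $c_2$ is an isomorphism
$$\Pic(S)=H_2(S,\Z)\longrightarrow H^2(\cB_k^{ss},\Z).$$

By (\ref{pfA}), the stack is a local complete intersection, smooth outside codimension $4$. Passing to its smooth locus changes neither $H^1$ and $H^2$ nor, by Grothendieck's parafactoriality theorem, the Picard group. On a smooth variety with $H^1=0$ the first Chern class is injective, and the same follows for a smooth quotient stack by the Borel construction. Thus $\Pic(\cB_k^{ss})$ embeds in $H^2(\cB_k^{ss},\Z)$.

Let $C\subset S$ be a smooth rational curve. The generator $\cO(\Theta)$ of $\Pic(\Bun_G(C))$ has first Chern class $c_2/[C]$, by (\ref{theta}) and Grothendieck--Riemann--Roch. Such curves generate $H_2(S,\Z)$, so the embedding is onto. \hfill$\square$

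\end{document}
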